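\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\D}{\Delta}
\newcommand{\sm}{\setminus}
\newcommand{\seq}{\subseteq}
\newcommand{\op}[1]{\textsf{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Greedy refinements and the recognition of simplicial trees in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic word RAM algorithm that decides whether a
simplicial complex is a tree, in time linear in the total size of its
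facets. It returns a good leaf order if the complex is a forest, and a
simplicial cycle otherwise. The same algorithm recognizes totally
balanced matrices, chordal bipartite graphs and strongly chordal graphs
in linear time. This removes the logarithmic factor from the bound of
Paige and Tarjan for these problems.
\end{abstract}

\section{Introduction}

The purpose of this paper is to show that simplicial trees can be
recognized in linear time.

Faridi~\cite{F1} introduced simplicial trees in the study of square-free
monomial ideals. Their definition involves every subcollection of the
facets, so it does not suggest an efficient test. Caboara, Faridi and
Selinger~\cite{CFS} proved that a connected complex is a tree exactly
when no three facets satisfy a certain connectivity condition. For $l$
facets and $n$ vertices this gives an algorithm with running time
$O(nl^4)$.

Better bounds follow from a theorem of Herzog, Hibi, Trung and
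Zheng~\cite{HHTZ}: a complex is a forest if and only if its incidence
matrix is totally balanced. A matrix is totally balanced if and only if
its rows and columns have a $\Gamma$-free ordering~\cite{AF,HKS}, and in
that case every doubly lexical ordering is $\Gamma$-free~\cite{Lu}. Let
$L$ be $n+l$ plus the sum of the cardinalities of the facets. A doubly
lexical ordering can be computed in time $O(L\log^2L)$ (Lubiw~\cite{Lu}),
$O(L\log L)$ (Paige and Tarjan~\cite{PT}), or $O(nl)$
(Spinrad~\cite{Sp}). To our knowledge, $O(\min\{L\log L,nl\})$ is the best
established bound for the recognition problem. Whether linear time is
possible is an old question, usually asked for chordal bipartite or
strongly chordal graphs; see~\cite{Sp2}. A linear algorithm was announced
in~\cite{Ue}, but as far as we know it was later found to contain an error.

We prove that time $O(L)$ suffices, with a certificate for either answer
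(Theorem~\ref{t:main}). After the definitions in Section~\ref{s:defs}, we
introduce greedy refinements in Section~\ref{s:cycles} and use them to
locate cycles. Section~\ref{s:char} characterizes trees in these terms. It
also shows that the facets of a forest can be collected in groups that
overlap very little, and that large facets distinguish few vertices.
These two properties let us choose the pivots of a greedy refinement at
constant amortized cost per incidence. The data structures are built in
Section~\ref{s:selectors} and the algorithm is given in
Section~\ref{s:algorithm}. Section~\ref{s:applications} contains the
applications to graphs and to facet ideals.

Several ingredients are borrowed. Greedy refinements are a variant of the
partition refinement in~\cite{Lu,PT}, with cardinalities in place of
lexicographic comparisons, and Lemma~\ref{l:trace} is modeled on Lubiw's
extraction of a cycle from a $\Gamma$. We also use maximum cardinality
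search~\cite{TY}, tree clustering in the manner of~\cite{Fre}, the rule
of processing the smaller half as in~\cite{PT}, charging to the cells of a
dense matrix as in~\cite{Sp}, and tables for very small subproblems as
in~\cite{GT}. The new part is the use of total balancedness itself to
speed up the refinement.

\paragraph*{Model of computation.}
The vertices are numbered $1,\ldots,n$ and each facet is given as a list.
We work on a word RAM with words of $\Theta(\log L)$ bits and the standard
operations, including multiplication. Logarithms are to base $2$. We use
two published data structures.
\begin{itemize}
\item Fibonacci heaps~\cite{FT} support insertion, finding the maximum and
increasing a key in amortized time $O(1)$, and deletion in amortized time
$O(\log t)$ when there are $t$ elements.
\item The deterministic structure of P\v{a}tra\c{s}cu and
Thorup~\cite{PTh} stores a set of $t$ integers of $w$ bits in linear
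space, with insertion, deletion, predecessor, rank and select in time
$O(1+\log t/\log w)$. This is $O(1)$ for $t=(\log L)^{O(1)}$.
\end{itemize}

\section{Facet complexes and set systems}\label{s:defs}

We follow the terminology of~\cite{CFS}.

\begin{definition}[Leaf, forest, cycle]
A \emph{facet complex} $\D$ is a collection of pairwise incomparable
subsets of a finite vertex set, called \emph{facets}. A facet $F$ is a
\emph{leaf} if it is the only facet, or if one of the sets $F\cap G$,
$G\in\D\sm\{F\}$, contains all the others. It is a \emph{good leaf} if
these sets form a chain. A \emph{forest} is a facet complex all of whose
nonempty subcollections have a leaf, and a \emph{tree} is a connected
forest. A \emph{cycle} is a minimal nonempty collection of facets without
a leaf. A \emph{good leaf order} is an enumeration $F_1,\ldots,F_l$ of the
facets in which each $F_i$ is a good leaf of $\{F_1,\ldots,F_i\}$.
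\end{definition}

Our algorithm restricts facets to subsets of the vertices, so we need to
allow inclusions.

\begin{definition}[Set system]
A \emph{set system} is a finite set $V$ of vertices with a finite family
of subsets of $V$, called \emph{rows}. An \emph{entry} is a pair $(F,x)$
with $F$ a row and $x\in F$. The \emph{size} of the system is the total
number of its vertices, rows and entries. A \emph{subsystem} is obtained by
deleting rows and vertices. The \emph{transpose} is obtained by exchanging
the roles of rows and vertices.
\end{definition}

\begin{definition}[Induced path, special cycle]
Consider a sequence of vertices and rows $x_0,G_1,x_1,\ldots,G_k,x_k$ in
which each $G_i$ contains $x_{i-1}$ and $x_i$ and no other vertex of the
sequence. It is an \emph{induced path} if $x_0,\ldots,x_k$ are distinct.
It is a \emph{special cycle} if $k\geq3$, $x_0=x_k$, and $x_1,\ldots,x_k$
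are distinct. A system without special cycles is \emph{totally balanced}.
\end{definition}

Total balancedness passes to subsystems and to the transpose.

\begin{theorem}[{\cite[Theorem 3.2]{HHTZ}}]\label{t:HHTZ}
A facet complex is a forest if and only if it is totally balanced.
\end{theorem}

\begin{definition}[$\Gamma$-free ordering]
A pair of linear orders, on the vertices and on the rows, is
\emph{$\Gamma$-free} if $F\cap G$ is an initial segment of $F$ whenever
the row $G$ precedes the row $F$.
\end{definition}

This is the usual notion with both orders reversed. For a facet complex,
the row order of a $\Gamma$-free ordering is a good leaf order. A system
with a $\Gamma$-free ordering is totally balanced, because the last row of
a special cycle would meet its two neighbors in incomparable sets.

\section{Cycles}\label{s:cycles}

In this section we show how to find a cycle once a simple kind of
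obstruction has been detected. A row \emph{splits} a set $C$ if it meets
$C$ and does not contain $C$.

\begin{definition}[Greedy refinement]
A \emph{refinement} of a set system is a rooted binary tree of nonempty
subsets of $V$, called \emph{classes}, with root $V$. Each nonterminal
class $C$ has a \emph{pivot}, a row $F_C$ that splits $C$. The left child
of $C$ is $C\cap F_C$ and its right child is $C\sm F_C$.

The terminal classes partition $V$ and are ordered from left to right.
We write $x\prec y$ if the terminal class of $x$ is strictly to the left
of that of $y$. We write $Y_C$ for the union of the terminal classes to
the left of $C$. The refinement is \emph{greedy} if, for every nonterminal
class $C$,
\[
 |F_C\cap Y_C|\geq|G\cap Y_C|\quad\text{for all rows $G$ that split $C$.}
\]
It is \emph{complete} if no row splits a terminal class.
\end{definition}

Every system with $V\neq\emptyset$ has a complete greedy refinement:
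repeatedly take the leftmost class that some row splits, and choose the
best pivot for it.

\begin{definition}[Bridge]
An induced path $x_0,G_1,\ldots,G_k,x_k$ with $k\geq2$ is a \emph{bridge}
of a refinement if $x_0\prec x_i$ and $x_k\prec x_i$ for all $0<i<k$.
\end{definition}

\begin{lemma}[A bridge leads to a special cycle]\label{l:trace}
Given a greedy refinement and a bridge with two rows, one can find a
special cycle in linear time.
\end{lemma}

\begin{proof}
We describe a step that turns any bridge $x_0,G_1,\ldots,G_k,x_k$ into a
special cycle or into another bridge. Reverse the bridge if necessary, so
that $x_k\not\prec x_0$. Let $C$ be the smallest class containing $x_k$ and
$x_1$, and put $F=F_C$. Since $x_k\prec x_1$, we have $x_k\in F$ and
$x_1\notin F$. The row $G_1$ contains $x_1$ and not $x_k$, so it splits
$C$. Let $i\geq1$ be least with $x_i\in F$. Then $i\geq2$.

If $x_0\in F$, then $x_0,G_1,\ldots,G_i,x_i,F,x_0$ is a special cycle.

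Suppose $x_0\notin F$. As $x_k$ lies in the left child of $C$ and
$x_k\not\prec x_0$, we have $x_0\in Y_C$. Thus
$x_0\in(G_1\cap Y_C)\sm F$, and greediness gives a vertex
$y\in(F\cap Y_C)\sm G_1$. Discard the part of the path after $x_i$, put
$G_{i+1}=F$, and let $j$ be least with $y\in G_j$. Then $2\leq j\leq i+1$,
and
\[
 x_0,G_1,x_1,\ldots,x_{j-1},G_j,y
\]
is an induced path. Its ends lie in $Y_C$, and its inner vertices lie in
$C$ or to the right of $C$. So it is a bridge.

The class $C'$ used in the next step contains an end and an inner vertex
of this new bridge. Classes are intervals of terminal classes, and any
two are nested or disjoint. Hence $C'\supsetneq C$, and the process ends
with a special cycle. Moreover, the pivots used are distinct, since the
pivot of a class splits none of its proper descendants.

For the time bound, number the terminal classes and store with each class
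its interval. All the classes $C$ are found in one ascent towards the
root. Keep the path in a double-ended list with consecutively numbered
positions. For each vertex, keep its position on the path, if any, and a
double-ended list of the rows of the path containing it. Adding or
discarding a row $G$ costs $O(|G|)$. Membership in $G_1$ can be tested in
constant time, so one scan of $F$ finds $i$ and $y$, and $j$ is read from
the list of $y$. Apart from the two initial rows, each row is added at
most once. The total time is therefore linear.
\end{proof}

The facets of a special cycle have no leaf, but they need not be minimal
with this property. This is easy to repair.

\begin{lemma}[From special cycles to cycles]\label{l:minimal}
Given a special cycle of a facet complex $\D$, one can find a cycle
contained in $\D$ in linear time.
\end{lemma}

\begin{proof}
Call a vertex \emph{harmless} for a special cycle if it belongs to at most
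one of its facets, to exactly two consecutive ones, or to all of them.
If $v$ is not harmless, there is an arc of at least three facets whose
two end facets contain $v$ and whose other facets do not. Closing this arc
through $v$ gives a special cycle. For this new special cycle $v$ is
harmless, and so is every vertex that was harmless before. We treat each
vertex once in this way.

To do so in linear time, keep the surviving facets in a circular list,
and precompute for each vertex the facets containing it, in cyclic order.
One pass through the list of $v$ finds the ends of a suitable arc: two
successive surviving members that are not successive in the circular
list. Each facet is deleted at most once.

At the end we have a special cycle with facets $G_1,\ldots,G_k$ for which
all vertices are harmless. These facets have no leaf. A nonempty proper
subcollection contains some $G_i$ but not $G_{i+1}$, with indices modulo
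$k$. In it, $G_i$ meets every other facet, except possibly $G_{i-1}$,
exactly in $G_1\cap\cdots\cap G_k$. So $G_i$ is a leaf of the
subcollection.
\end{proof}

\section{Characterization and structure of trees}\label{s:char}

A single complete greedy refinement decides whether a complex is a
forest. Given one, choose a linear order of the vertices that extends
$\prec$. Order the rows lexicographically: $G$ precedes $F$ if the first
vertex in which they differ belongs to $G$. Equal rows are ordered
arbitrarily. We call the result an \emph{associated ordering}.

\begin{theorem}[Greedy characterization]\label{t:char}
Let a complete greedy refinement of a set system be given. The system is
totally balanced if and only if an associated ordering is $\Gamma$-free.
From the refinement one can obtain, in linear time, a $\Gamma$-free
ordering or a special cycle.
\end{theorem}

\begin{proof}
An associated ordering is computed in linear time by radix sorting. We
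apply Lubiw's local test~\cite{Lu}. For each entry $(F,x)$, let $y$ be the
vertex just before $x$ in $F$, and let $G$ be the row just before $F$
among the rows containing $x$. If both exist, test whether $y\in G$.
Handling together all tests with the same $G$ takes linear time.

Suppose all tests succeed. Let $G$ precede $F$, let $y$ precede $x$, and
let $x,y\in F$ and $x\in G$. We show that $y\in G$, by induction on the
distance from $G$ to $F$ plus the distance from $y$ to $x$. If $F$ has a
vertex $y'$ strictly between $y$ and $x$, induction gives first $y'\in G$
and then $y\in G$. If a row $G'$ strictly between $G$ and $F$ contains
$x$, induction gives first $y\in G'$ and then $y\in G$. The remaining case
is one of the tests. So the ordering is $\Gamma$-free.

Suppose a test fails. The first vertex $z$ in which $G$ and $F$ differ
lies in $G\sm F$ and precedes $y$. Then $y,F,x,G,z$ is an induced path.
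By completeness, neither $y$ nor $z$ is in the terminal class of $x$. The
path is therefore a bridge, and Lemma~\ref{l:trace} gives a special cycle.
\end{proof}

It remains to construct a complete greedy refinement quickly. We need
three structural facts. The first is a weak form of a bound of
Anstee~\cite{An}.

\begin{corollary}[There are few small rows]\label{c:count}
A totally balanced system on $u$ vertices has at most $uD$ distinct
nonempty rows of cardinality at most $D$. In particular, it has at most
$u^2$ distinct nonempty rows.
\end{corollary}

\begin{proof}
In a $\Gamma$-free ordering, the rows with a given last vertex form a
chain.
\end{proof}

Two vertices are \emph{twins} for a family of rows if they belong to the
same members of the family.

\begin{lemma}[Large rows distinguish few vertices]\label{l:twins}
Let $D$ be a positive integer. In a system of size at most $M$, consider
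a nonempty family of rows, each with more than $D^3$ vertices. In time
$O(M)$ one can compute its twin classes, and either confirm that there
are at most $3M/D$ of them, or find a subsystem of size at most $5M/D$
that is not totally balanced.
\end{lemma}

\begin{proof}
The twin classes are found by splitting $V$ by each row in turn. The
family has $m\leq M/D^3$ rows. At most $M/D$ vertices lie in more than $D$
of these rows, and at most one twin class lies in none. If there are at
most $mD$ other twin classes, the bound $3M/D$ follows. Otherwise, take one
vertex from each of $mD+1$ of them. These vertices and the $m$ rows form a
subsystem of size at most $m+(mD+1)(D+1)\leq5M/D$, whose transpose violates
Corollary~\ref{c:count}.
\end{proof}

\begin{definition}[Grouping, excess]
A \emph{grouping} is a partition of the rows into \emph{groups}. The
\emph{support} of a group is the union of its rows. Let $\beta(x)$ be the
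number of supports containing $x$, or $1$ if there are none, and put
$\beta(A)=\sum_{x\in A}\beta(x)$. The \emph{excess} of the grouping is
$\beta(V)-|V|$.
\end{definition}

\begin{lemma}[Groups with small overlap]\label{l:group}
Let $s\geq k\geq1$, and consider a system on $N$ vertices whose rows have
at most $k$ vertices each. In linear time one can find either a special
cycle, or a grouping with supports of cardinality at most $4s$ and excess
at most $kN/s$.
\end{lemma}

\begin{proof}
Ignore vertices that lie in no row. We first run maximum cardinality
search~\cite{TY}: repeatedly select an unselected row with the most marked
vertices, and mark its unmarked vertices. With the rows kept in buckets
by their counts, this takes linear time. The nonempty sets of vertices
marked in the successive steps are the terminal classes of a greedy
refinement, whose nonterminal classes are sets of unmarked vertices.

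Take the first selected row as a root. For any other row $G$, let $S$ be
the set of vertices of $G$ that were marked before $G$ was selected. If
$S=\emptyset$, make $G$ a child of the root. Otherwise, make $G$ a child of
the row $R$ that marked the last marked vertex $x$ of $S$, and test whether
$S\seq R$. These tests take linear time when children of the same row are
handled together.

Suppose that $a\in S\sm R$. Then $a$ was marked before $R$ was selected.
Since $R$ was preferred to $G$, some $y\in R\sm G$ was also marked before
that step. So $a,G,x,R,y$ is a bridge, and Lemma~\ref{l:trace} gives a
special cycle.

If all tests succeed, every vertex of a row is either marked by that row
or belongs to its parent. Let the \emph{mass} of a set of rows be the
number of vertices they marked. Working upwards, we give each row $R$ a
\emph{remainder} of mass less than $s+k$, as follows. Collect the
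remainders of the children of $R$ one at a time. Whenever the collected
mass reaches $s$, declare the collected rows a group and start again. The
rows left over, together with $R$, form the remainder of $R$. The
remainder of the root is the last group.

A group declared at $R$ has mass at least $s$ and less than $2s+k$. The
parent of each of its rows is in the group or equals $R$. Hence each
vertex of its support is marked by a row of the group or belongs to $R$.
The support thus has at most $2s+2k\leq4s$ vertices, of which at most $k$
were marked outside the group. There are at most $N/s$ such groups. The
last group marked all of its own support. Since each vertex is marked
once, the excess is at most $kN/s$.
\end{proof}

\section{Selecting pivots}\label{s:selectors}

We now build the data structures that find pivots. Let $L$ be the size of
the input, which we assume to exceed a suitable absolute constant, and put
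\[
 \lambda=\lceil\log L\rceil,\qquad \mu=\lceil\log\lambda\rceil,\qquad
 T_1=\lambda^9,\qquad T_2=\mu^9.
\]
All systems in this section are subsystems of the input with distinct
nonempty rows. We call their vertices \emph{items}, because later an item
may stand for a whole twin class.

\begin{definition}[Selector]
A \emph{selector} for a set system maintains an ordered partition of the
items not yet removed into classes, and an integer weight in $[0,L]$ for
each row. Each entry is \emph{live} or \emph{dead}. Initially there is one
class, the weights are given, and all entries are live. A row is
\emph{available} if it has a live entry in the first class $C$. The
operations are:
\begin{itemize}
\item \op{top}: return an available row of largest weight, if there is one;
\item \op{take}: list and kill the live entries in $C$ of the row returned
by \op{top};
\item \op{raise}$(F)$: add $1$ to the weight of $F$;
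\item \op{split}$(A)$: given a list of a nonempty proper subset $A$ of $C$,
replace $C$ by $A$ and $C\sm A$, in a prescribed order;
\item \op{remove}$(x)$: delete the item $x\in C$, and delete $C$ if it
becomes empty.
\end{itemize}
The \emph{load} $\Lambda$ of a run is the size of the system, plus the
number of operations, plus the total length of the lists $A$. We write $e$
for the number of \op{take} operations. Running times refer to a whole
run and include the construction.
\end{definition}

Every selector keeps its classes as doubly linked lists. The cardinality
of the first class, a member of it, and the class of any item are
available in constant time. We say that there are \emph{few weights} if
at each moment the rows have at most $\lambda^{21}$ distinct weights.

\begin{remark}[Interruptions]\label{r:interrupt}
The input need not be totally balanced. We therefore check the structural
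facts that we use, and \emph{interrupt} the computation in three cases.
\begin{enumerate}
\item Lemma~\ref{l:group} returns a special cycle.
\item Lemma~\ref{l:twins} returns a subsystem that is not totally balanced.
We only use this lemma with $M\leq L$ and $D\geq\mu^3$.
\item A \emph{count check} fails. This check is applied to systems on
$u\leq4\lambda^{10}$ vertices, and verifies that there are at most $u^2$
rows. If there are more, then $u^2+1$ of them form a subsystem of size
$O(\lambda^{30})$ that violates Corollary~\ref{c:count}.
\end{enumerate}
In the last two cases we obtain a subsystem of size at most $L/2$ that is
not totally balanced. The time bounds below hold for every input, up to
the moment of an interruption.
\end{remark}

\subsection{Combining selectors}

\begin{lemma}[Combination]\label{l:combine}
Consider a grouping with excess $b$, and let $B$ be $2$ plus the sum of
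$\beta(x)$ over all items. Selectors for the groups, each on its own
support, can be combined into a selector for the whole system. Each
\op{take} causes one \op{take} in one group, and the following hold.
\begin{enumerate}
\item[(a)] The total load of the groups is $O(\Lambda+B\log B)$, and the
time spent outside their selectors is
$O(\Lambda+(B\log B+e)\log B)$.
\item[(b)] If there are few weights, one can instead make both quantities
$O(\Lambda+b\log B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The selector of a group maintains the partition induced on its support.
Each class of the whole system has a priority queue. A group with an
available row in its own selector is \emph{filed} in the queue of the class
that contains the group's first class. Its key is the weight of its top
row. Every group whose support meets the first class $C$ has its own
first class inside $C$. So the maximum of the queue of $C$ answers
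\op{top}.

The operations \op{take} and \op{raise} are passed to the group of the
row concerned. After \op{take} we file that group anew. After \op{raise}
we need at most to increase its key. The operation \op{remove}$(x)$ is
passed to the groups whose support contains $x$, and they are filed anew.

For \op{split}$(A)$, let $S$ be whichever of $A$ and $C\sm A$ has the
smaller value of $\beta$. We store $\beta(C)$ with $C$, so $S$ can be listed
in time $O(|A|+|S|)$. The other side inherits the record and the queue of
$C$, and $S$ gets new ones. For each group whose support $U$ meets $S$, we
call \op{split}$(S\cap U)$, with the appropriate order, unless $S\cap U$ is
the group's entire first class. We then file the group anew. The other
groups need no attention. This costs $O(|A|+\beta(S))$ time and load, and
$O(\beta(S))$ queue operations.

We bound the sum of $\beta(S)$ over all splits in two ways. When an item
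lies in $S$, the value of $\beta$ on its class is at least halved. Hence
\begin{equation}\label{e:half}
 \sum\beta(S)\leq B\log B .
\end{equation}
For the second bound put $b(A)=\beta(A)-|A|$. If $b(A)\leq|A|$, then
$\beta(S)\leq2|A|$. Otherwise $\beta(A)<2b(A)$. Put
$t=\beta(C\sm A)/\beta(A)$. Since $\min\{1,t\}\leq\log(1+t)$,
\[
 \beta(S)=\beta(A)\min\{1,t\}\leq2b(A)\log\frac{\beta(C)}{\beta(A)} .
\]
Charge $2(\beta(x)-1)\log(\beta(C)/\beta(A))$ to each $x\in A$. The value of
$\beta$ on the class of $x$ never increases, so the charges to $x$ sum to
at most $2(\beta(x)-1)\log B$. Hence
\begin{equation}\label{e:excess}
 \sum\beta(S)\leq2\sum|A|+2b\log B .
\end{equation}

For (a), use Fibonacci heaps. By~\eqref{e:half} there are $O(B\log B+e)$
deletions, each costing $O(\log B)$, and the other queue operations take
constant amortized time. For (b), store the distinct keys of each queue in
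the structure of~\cite{PTh}, with a doubly linked list of groups for each
key. All queue operations then take constant time, and~\eqref{e:excess}
gives the claim, since $B=O(\Lambda)$.
\end{proof}

\subsection{Dense and tiny systems}

\begin{lemma}[Dense systems]\label{l:dense}
Let $2\leq\nu\leq L$. A system with $h\leq\nu$ rows and $u\leq\nu$ items
has a selector with running time $O(\Lambda+hu+(u+e)\log\nu)$.
\end{lemma}

\begin{proof}
For each item, store its live entries as a vector of $h$ bits, packed
$\lambda$ to a word. For each class, store an array of $h$ counters, giving
the number of live entries of each row in that class. Keep the available
rows in a Fibonacci heap. The heap is rebuilt in time $O(h)$ after every
\op{split} or \op{remove}, and there are fewer than $2u$ such operations.

The operations \op{top} and \op{raise} take constant amortized time, and
\op{remove} updates the counters in time $O(h)$. For \op{take}, scan the
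first class, clear the bits and the counter of the row, and delete the row
from the heap. The row never again has a live entry in any part of this
class. Each pair of a row and an item is therefore scanned at most once,
and all \op{take} operations cost $O(hu+e\log\nu)$.

For \op{split}, let $S$ be the side with fewer items. We compute the
counters of $S$ by adding its bit vectors, and get those of the other side
by subtraction. To add the vectors, represent $\lambda$ numbers of $j$ bits
by $j$ words, one word for each binary digit. Schoolbook addition of two
such tuples takes $O(j)$ Boolean word operations. Adding $|S|$ words along
a balanced binary tree thus costs $O(\sum_j j|S|/2^j)=O(|S|)$. Reading off
one counter costs $O(1+\log|S|)$. So the counters are updated in time
\[
 O\bigl(|S|(1+h/\lambda)+h(1+\log|S|)\bigr).
\]
Regard a removal as splitting off one item, so that the classes form a
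binary hierarchy on $u$ items. Then $\sum|S|\leq u\log u$. Also, at most
$u/2^j$ splits have two sides of cardinality at least $2^j$, which gives
$\sum(1+\log|S|)=O(u)$. Since $\log u\leq\lambda$, the total is
$O(u\log u+hu)$.
\end{proof}

\begin{lemma}[Tiny systems]\label{l:tiny}
After a single preprocessing step of cost $o(L)$, every system with
$u\leq4\mu^{10}$ items and at most $u^2$ rows has a selector with running
time $O(\Lambda)$.
\end{lemma}

\begin{proof}
Encode in one string the matrix of live entries, the ordered partition,
and the list of the row numbers sorted by weight. This takes $O(\mu^{30})$
bits. Store the pairs (weight, row number) in the structure
of~\cite{PTh}, so that the position of a row in the sorted list can be
found in constant time after each \op{raise}.

The answer to any operation, and its effect on the string, are determined
by the string and by $O(\mu^{30})$ further bits: a row and its new
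position, an item, or a set of items and an order. We tabulate these
functions in time $2^{O(\mu^{30})}=o(L)$. The initial string is built in
linear time. Sets of items are converted between lists and bit masks in
constant time per element, using one more table.
\end{proof}

\subsection{General systems}

\begin{proposition}[Arbitrary rows]\label{p:general}
Let $2\leq\nu\leq L$. A system with $N\leq\nu$ items and at most $\nu$ rows
has a selector with running time $O(\Lambda+(N+e)\log^3\nu)$.
\end{proposition}

\begin{proof}
For each $j\geq0$, apply Lemma~\ref{l:group} with $k=s=2^j$ to the rows $F$
with $2^{j-1}<|F|\leq2^j$, on their union. Every row has more than an
eighth of the items in the support of its group. Hence the products $hu$,
over all groups, sum to at most eight times the number of entries. For
each $j$ the cardinalities of the supports sum to at most $2N$, so the
resulting grouping of all rows has $B=O(N\log\nu)$. Use
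Lemma~\ref{l:dense} for each group and combine by
Lemma~\ref{l:combine}(a).
\end{proof}

\begin{proposition}[Rows of bounded cardinality]\label{p:bounded}
Consider a system with $N$ items and few weights.
\begin{enumerate}
\item[(a)] If every row has at most $T_1$ items, there is a selector with
running time $O(\Lambda+(N+e)\mu^3)$.
\item[(b)] If every row has at most $T_2$ items, there is a selector with
running time $O(\Lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases, apply Lemma~\ref{l:group} with $k=T_1$ and $s=\lambda T_1$.
The excess is at most $N/\lambda$, so $b\log B=O(N)$. By
Lemma~\ref{l:combine}(b), combining selectors for these groups takes time
$O(\Lambda)$ and gives them total load $O(\Lambda)$. Each support has at
most $4\lambda^{10}$ items, and their cardinalities sum to at most $2N$.
After a count check, each group has at most $16\lambda^{20}$ rows.

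For (a), use Proposition~\ref{p:general} on each group, with
$\nu=16\lambda^{20}$. Here $\log\nu=O(\mu)$.

For (b), apply Lemma~\ref{l:group} again inside each group, with $k=T_2$
and $s=\mu T_2$. If the group has $N'$ items, the new excess is at most
$N'/\mu$ and $\log B=O(\mu)$. So Lemma~\ref{l:combine}(b) again costs only a
constant factor. The new supports have at most $4\mu^{10}$ items, and
after a count check Lemma~\ref{l:tiny} applies to them.
\end{proof}

\section{A linear-time tree decision algorithm}\label{s:algorithm}

We construct a complete greedy refinement from left to right. A vertex is
\emph{finished} once its class has been declared terminal. For every input
row we maintain the number of its finished vertices, at total cost $O(L)$.

The construction is recursive, with three levels $d=0,1,2$. Put $T_0=|V|$
and $T_3=0$. A call at level $d$ receives a class $S$ with $|S|\leq T_d$,
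at a moment when the finished vertices are exactly those of $Y_S$. It
builds the part of the refinement below $S$. The first call has $S=V$ and
$d=0$.

The call works with the \emph{local system} on $S$, whose rows are the
distinct nonempty sets $F\cap S$ for input rows $F$. Each local row is
represented by an input row $F$ that gives this intersection and has
$|F\cap Y_S|$ as large as possible. This number is its initial weight. If
$d\geq1$, we apply a count check to the local system.

If $d=2$, the call uses one selector, given by Lemma~\ref{l:tiny}. If
$d\leq1$, it uses the following three, omitting any that would have no
rows.
\begin{center}
\begin{tabular}{llll}
rows & cardinality & items & selector\\ \hline
long & $>T_1$ & twin classes for the long rows
 & Prop.~\ref{p:general}, $\nu=L$\\
medium & in $(T_2,T_1]$ & twin classes for the long
 & Prop.~\ref{p:bounded}(a)\\
 & & and medium rows together & \\
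short & $\leq T_2$ & vertices of $S$ & Prop.~\ref{p:bounded}(b)
\end{tabular}
\end{center}
The twin classes are computed and checked by Lemma~\ref{l:twins}, with
$D=\lambda^3$ and $D=\mu^3$ respectively. Choosing one vertex in each item
identifies each of these systems with a subsystem of the input. At level
$1$ there are no long rows.

The medium and short selectors have few weights. At level $0$ their
weights will never exceed $T_1$, and at level $1$ there are at most $T_1^2$
rows.

The call keeps a list of classes partitioning the unfinished vertices of
$S$, and for each item a list of its unfinished vertices. To
\emph{discharge} the first class $A$ means to delete it from the list, to
call \op{raise}$(F)$ once for every local entry $(F,x)$ with $x\in A$, and
to \op{remove} each item whose last unfinished vertices were in $A$.

\begin{algorithm}[Refinement algorithm]\label{a:refine}~\\
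Input: a class $S$ and a level $d$, as above.\\
Output: the part of a complete greedy refinement below $S$.
\begin{enumerate}
\item Build the local system and its selectors. Put $\tau=T_{d+1}$, and let
the list consist of $S$.
\item While the list is nonempty, let $C$ be its first class and do one of
the following.
\begin{enumerate}
\item If $|C|\leq\tau$, call the algorithm on $C$ at level $d+1$, and
discharge $C$.
\item Otherwise, if no selector has an available row, declare $C$ terminal
and discharge it.
\item Otherwise, let $F$ be an available row of largest weight among all
the selectors. Apply \op{take} to it, and expand the listed items to obtain
$A=F\cap C$. If $A=C$, do nothing more. If $A\neq C$, make the
representative of $F$ the pivot of $C$, and replace $C$ in the list by $A$
followed by $C\sm A$. Then:
\begin{enumerate}
\item if $|F|>\tau$, perform the corresponding \op{split} in every selector;
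\item if $|F|\leq\tau$, call the algorithm on $A$ at level $d+1$, and
discharge $A$.
\end{enumerate}
\end{enumerate}
\end{enumerate}
\end{algorithm}

At level $2$ we have $\tau=0$, so no further calls are made.

\begin{proposition}[Correctness]\label{p:correct}
Unless it is interrupted, Algorithm~\ref{a:refine} on $V$ at level $0$
produces a complete greedy refinement.
\end{proposition}

\begin{proof}
In every call, the following hold at the start of each iteration.
\begin{enumerate}
\item[(1)] The finished vertices are those of $Y_C$. The weight of a local
row with representative $F$ is $|F\cap Y_C|$.
\item[(2)] The unfinished vertices of an item lie in one class of the list,
and the partition in each selector is the one induced by the list.
\item[(3)] If a row has a dead entry in a class, then it contains that
class and all its entries in that class are dead.
\end{enumerate}
Discharging preserves (1). For (2), a row with more than $\tau$ vertices is
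a union of items of every selector of the call: at level $0$ it is long,
at level $1$ it is medium, and at level $2$ the items are vertices. So step
(c)(i) cuts no item. Step (c)(ii) may cut items, but $A$ is discharged at
once, and what remains of those items lies in $C\sm A$. Property (3) holds
because, after a \op{take}, the set $F\cap C$ is either a class or
finished, and classes only become smaller. By (2) and (3), the set obtained
in step (c) is indeed $F\cap C$.

Now let $G$ be an input row that splits $C$, and let $G'$ be the
representative of $G\cap S$. The rows $G$ and $G'$ agree on $S$, and
$|G'\cap Y_S|\geq|G\cap Y_S|$. Since $Y_S\seq Y_C\seq Y_S\cup S$, it follows
that $|G'\cap Y_C|\geq|G\cap Y_C|$. By (3), the local row $G\cap S$ is
available. Hence every pivot satisfies the greedy condition, and no row
splits a class that is declared terminal. Each iteration finishes a vertex
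or kills an entry, so the algorithm stops.
\end{proof}

\subsection{Complexity}

\begin{proposition}[Running time]\label{p:time}
Algorithm~\ref{a:refine} on $V$ at level $0$ finishes or is interrupted
within time $O(L)$.
\end{proposition}

\begin{proof}
Consider one call. Let $M$ be the size of the subsystem formed by $S$ and
all input rows that meet $S$. We show that the call takes time $O(M)$,
apart from its recursive calls.

The local system is built in time $O(M)$. We scan the rows containing each
vertex of $S$, and detect equal intersections by splitting the set of
these rows by one vertex after another. Scratch arrays are shared between
calls, and only the cells used are cleared.

There are $O(M)$ iterations. Each local entry $(F,x)$ contributes to a set
$A$ in step (c) at most once, so these sets have total cardinality at most
$M$. The lists passed to \op{split} are obtained by scanning them.
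Discharging causes one \op{raise} for each local entry and one
\op{remove} for each item. Thus the work outside the selectors, and the
load of each selector, are $O(M)$. This settles the case $d=2$, and also
the short selector.

For the long selector put $D=\lambda^3$, and for the medium selector put
$D=\mu^3$. In either case the running time is $O(M+(N+e)D)$, where
$N\leq3M/D$ by Lemma~\ref{l:twins}. It remains to bound $e$.

A \op{take} with $A=C$ accounts for $|C|>\tau\geq D^3$ local entries, so
there are at most $M/D^3$ of these. In a \op{take} with $A\neq C$, the row
$F$ is a union of items of its own selector. It therefore divides the items
of $C$ into two nonempty parts that never again share a class. This can
happen at most $N-1$ times. Hence $e=O(M/D)$, and the selector takes time
$O(M)$.

The sets $S$ treated at one level are pairwise disjoint, so their values
of $M$ sum to at most $2L$. There are three levels, and the tables of
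Lemma~\ref{l:tiny} cost $o(L)$.
\end{proof}

\begin{theorem}[Main Theorem]\label{t:main}
There is a deterministic algorithm that, given a set system of size $L$,
returns in time $O(L)$ a $\Gamma$-free ordering or a special cycle. Given a
facet complex $\D$ of size $L$, it returns in time $O(L)$ a good leaf order
if $\D$ is a forest, and a cycle contained in $\D$ otherwise. In
particular, it can be decided in time $O(L)$ whether $\D$ is a tree.
\end{theorem}

\begin{proof}
The case $V=\emptyset$ is trivial. If $L$ is below the absolute constant of
Section~\ref{s:selectors}, construct a complete greedy refinement directly.
Otherwise run Algorithm~\ref{a:refine}. Once we have the refinement,
Theorem~\ref{t:char} gives the required output.

If the algorithm is interrupted, then by Remark~\ref{r:interrupt} we have a
special cycle, or a subsystem of size at most $L/2$ that is not totally
balanced. In the second case we start again on that subsystem. The result
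must be a special cycle, and it is also one of the original system. By
Proposition~\ref{p:time}, the total time is $O(L+L/2+L/4+\cdots)=O(L)$.

For a facet complex, a $\Gamma$-free ordering gives a good leaf order, and
shows by Theorem~\ref{t:HHTZ} that $\D$ is a forest. A special cycle gives
a cycle by Lemma~\ref{l:minimal}. Connectedness is tested by a search of
the incidence graph.
\end{proof}

\begin{remark}
The bound is linear in the length of the input, so its order cannot be
improved. The result is asymptotic: the thresholds were chosen to simplify
the proof, and the implied constants are very large. The proof uses word
operations, so it does not give a linear bound for pointer machines. Nor
does it compute doubly lexical orderings of arbitrary matrices in linear
time.
\end{remark}

\section{Applications}\label{s:applications}

\subsection{Matrices and graphs}

Totally balanced set systems are also known as $\beta$-acyclic
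hypergraphs. Theorem~\ref{t:main} recognizes them, and equivalently totally
balanced $0$--$1$ matrices given by the positions of their ones, in linear
time.

A bipartite graph is \emph{chordal bipartite} if it has no induced cycle of
length at least six. A graph is \emph{strongly chordal} if it is chordal
and every even cycle of length at least six has a chord whose ends are at
odd distance along the cycle.

\begin{corollary}
For a graph with $n$ vertices and $m$ edges, it can be decided in time
$O(n+m)$ whether it is chordal bipartite, and whether it is strongly
chordal. In the latter case, a strong elimination ordering can be found in
the same time.
\end{corollary}

\begin{proof}
For a bipartite graph, take as rows the neighborhoods of the vertices on
one side. Special cycles are then exactly the induced cycles of length at
least six.

By Farber's theorem~\cite{Far}, a graph is strongly chordal if and only if
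the system of its closed neighborhoods $N[u]$ is totally balanced. Take a
$\Gamma$-free ordering of this system. For a vertex $v$, let $W$ consist of
$v$ and the vertices before it. The sets $N[u]\cap W$ with $u\in N[v]$ form
a chain. So the reversed vertex order is a simple elimination ordering.
Sawada and Spinrad~\cite{SS} convert any simple elimination ordering into a
strong elimination ordering in linear time.
\end{proof}

\subsection{Facet ideals}

Assume that every vertex of $\D$ lies in a facet. The \emph{facet ideal} of
$\D$ is generated by the monomials $\prod_{x\in F}x$ for $F\in\D$. For a
tree, this ideal is Cohen--Macaulay if and only if $\D$ is
\emph{grafted}~\cite{F2}. By~\cite[Section~6]{CFS}, a complex is grafted if
and only if every vertex lies in exactly one leaf and all leaves are good.
The test for this condition given there takes time $O(nl^2\log l)$.

\begin{corollary}
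It can be decided in linear time whether a facet complex is grafted.
Hence, given the minimal generators of a square-free monomial ideal, one
can decide in linear time whether it is the facet ideal of a tree, and if
so, whether it is Cohen--Macaulay.
\end{corollary}

\begin{proof}
Every leaf has a \emph{free} vertex, that is, one lying in no other facet.
If every vertex lies in a leaf, then conversely every facet with a free
vertex is a leaf. So $\D$ is grafted if and only if the facets with a free
vertex partition the vertex set and are good leaves.

The partition condition is checked by counting. If it holds, the nonempty
sets $F\cap G$, where $F$ has a free vertex and $G\neq F$, have total
cardinality at most $L$ and can be listed in time $O(L)$. Sort them by $F$
and by cardinality with a radix sort, and test consecutive sets with the
same $F$ for inclusion. The second statement now follows from
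Theorem~\ref{t:main}.
\end{proof}

\end{document}
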